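\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cor}{\mathcal C}
\newcommand{\nil}{\mathcal N}
\newcommand{\nul}{\mathbf e}
\newcommand{\sA}{\mathcal A}
\newcommand{\m}{\mathsf m}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\Neg}{\mathrm{Neg}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\floor}[1]{\lfloor#1\rfloor}

\title{\bfseries On the structure of polynomial multicorrelation sequences along sparse sequences}
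\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the null-sequence in the decomposition of a polynomial multicorrelation sequence of commuting transformations stays null along every nonconstant integer polynomial, evaluated at the integers or at the primes, and along $\floor{n^c}$ for every $c>0$. Our results settle a conjecture of Frantzikinakis and Kuca on this error term and a conjecture of Frantzikinakis on averages along fractional powers. Both conjectures were known for two transformations. The proof combines basic functions with a descent through subgroups of the acting group.
\end{abstract}

\section{Introduction}

Given a $\Z^d$-system $(X,\mu,T_1,\ldots,T_d)$, functions $f_0,\ldots,f_k\in L^\infty(\mu)$ and polynomials $p_{i,j}\in\Z[t]$, the associated \emph{multicorrelation sequence} is
\begin{equation}\label{eq:C}
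\cor(n)=\int f_0\cdot\Big(\prod_{i=1}^dT_i^{p_{i,1}(n)}\Big)f_1\cdots\Big(\prod_{i=1}^dT_i^{p_{i,k}(n)}\Big)f_k\,d\mu,\qquad n\in\Z.
\end{equation}
A \emph{nilsequence} is a sequence $F(g^nx)$, where $x$ is a point of a nilmanifold $G/\Delta$, $g\in G$, and $F$ is smooth. A \emph{generalized nilsequence} is a uniform limit of nilsequences. A bounded sequence $\nul$ is a \emph{null-sequence} if the averages of $|\nul|^2$ over intervals tend to $0$ as their lengths tend to infinity. Starting with Bergelson, Host and Kra \cite{BHK}, many authors have sought decompositions
\begin{equation}\label{eq:dec}
\cor=\nil+\nul
\end{equation}
into a generalized nilsequence and a null-sequence. Leibman \cite{Lei10,Lei15} obtained \eqref{eq:dec} for one transformation and polynomial iterates. For commuting transformations, Frantzikinakis \cite{Fr15} proved an approximate version and Leng \cite{Leng} treated linear iterates. Recently Andreevski and Hern\'andez \cite{AH} proved \eqref{eq:dec} for all polynomial iterates, and even for nilpotent actions.

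The decomposition is unique, but it does not control $\nul$ on a sparse set. Say that $\nul$ is \emph{null along} $a\colon\N\to\Z$ if
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N|\nul(a(n))|^2=0.
\]
This can fail already for $k=1$: the Riesz product $\prod_j(1+\cos(2\pi3^jx))$ has no atoms, yet its Fourier coefficients at the powers of $3$ equal $1/2$. For one transformation, Le \cite{Le} proved that $\nul$ is null along polynomials, primes and $\floor{n^c}$. For commuting transformations, Le, Moreira and Richter \cite{LMR} obtained an approximate decomposition along the primes, and Leng \cite{Leng} an exact one for linear iterates. Frantzikinakis and Kuca \cite[Conjecture~3]{FK} conjectured that for $\int f_0\cdot T_1^nf_1\cdots T_k^nf_k\,d\mu$ the error is null along polynomials and fractional powers, evaluated at the integers or at the primes. They proved this for $k=2$. We prove it for every $k$, and we allow polynomial iterates. Write $\mathrm p_n$ for the $n$-th prime.

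\begin{theorem}\label{main}
For every $d,k\in\N$, all polynomials $p_{i,j}\in\Z[t]$, every $\Z^d$-system, and all $f_0,\ldots,f_k$ bounded by $1$, the sequence \eqref{eq:C} equals $\nil+\nul$, where $\nil$ is a generalized nilsequence bounded by $1$ and $\nul$ is a null-sequence which is also null along
\begin{itemize}
\item[(i)] $q(n)$ and $q(\mathrm p_n)$, for every nonconstant $q\in\Z[t]$;
\item[(ii)] $\floor{n^c}$, for every $c>0$;
\item[(iii)] $\floor{\mathrm p_n^c}$, for every $c>0$, provided that the $p_{i,j}$ have degree at most $1$.
\end{itemize}
\end{theorem}

The linear case of the following consequence is a conjecture of Frantzikinakis \cite[Problem~5]{Fr10}, in the form given in \cite[Conjecture~1]{FK}. It was proved in \cite{FK} for two transformations.

\begin{corollary}\label{cor:limit}
For every sequence \eqref{eq:C} and every positive noninteger $c$,
\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\cor(\floor{n^c})=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\cor(n).
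\]
\end{corollary}

A polynomial is \emph{intersective} if it has a root modulo every positive integer.

\begin{corollary}\label{cor:rec}
Suppose that $p_{i,j}(0)=0$ for all $i,j$, and that $f_0=\dots=f_k=1_A$ with $\mu(A)>0$. If $a(n)=\floor{n^c}$ with $c>0$, or $a\in\Z[t]$ is nonconstant and intersective, then $\lim_{N\to\infty}\frac1N\sum_{n=1}^N\cor(a(n))>0$.
\end{corollary}

This gives the multidimensional polynomial Szemer\'edi theorem along fractional powers. It also proves the joint intersectivity conjecture of Bergelson, Leibman and Lesigne \cite{BLL} for the families $p_{i,j}\circ a$, and in particular for any number of equal polynomials. The case of two polynomials is in \cite{FK}, and that of pairwise independent polynomials is in \cite{FS}.

Theorem~\ref{main} strengthens the conclusion of \cite{AH} for commuting transformations, and it uses that result as an input. We do not know whether it holds for all nilpotent actions, or whether the restriction in (iii) can be removed. We also do not treat the general Hardy field sequences allowed in \cite{FK}.

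Following \cite{AH} and Walsh \cite{Walsh}, we split one function into a basic part, which is handled by induction, and an orthogonal part. The new work is to show that the orthogonal part stays negligible along $a$. For each subgroup $H$ of infinite index, we separate the iterates that stay in $H$ from the others, and apply induction on $d$ to the former. This shows that an obstruction must be structured in some direction outside $H$. A descent argument accumulates such directions until they span a subgroup of finite index, and there the obstruction can be ruled out. The descent is a soft relative of degree lowering and seminorm smoothing \cite{Peluse,FK25,FK}. Its setting draws on the extensions of Austin \cite{Austin} and Host \cite{Host}, on concatenation \cite{TZ}, and on the model-theoretic notion of internality.

\section{Preliminaries}

\subsection{Basic tools for polynomial averages}

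Put $\Gamma=\Z^d$. A \emph{system} $X$ is a standard probability space $(X,\mu)$ with a measure-preserving action $(T^\gamma)_{\gamma\in\Gamma}$. We identify a factor with its invariant $\sigma$-algebra and with its $L^2$ space. For an abelian group $P$, we write $P[n]$ for the polynomials in $n$ with coefficients in $P$. A \emph{product} with \emph{iterates} $g_1,\ldots,g_k$ is a sequence
\[
\Phi_t=T^{g_1(t)}f_1\cdots T^{g_k(t)}f_k,\qquad g_i\in\Gamma[t],\quad f_i\in L^\infty(\mu).
\]
Thus multicorrelation sequences are the sequences $\int\Phi_t\,d\mu$. We use the same word when $t$ ranges over $\Z^r$.

We write $\E_n$ for the limit of averages over $n\in\Z^r$, when it exists along all F\o lner sequences. For products it exists in $L^2$ by Walsh's theorem \cite{Walsh,ZK}. Consequently, iterated averages of products may be taken in any order \cite{BL15}. We refer to this as the \emph{Fubini principle}.

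\begin{theorem}[Andreevski and Hern\'andez \cite{AH}]\label{AH}
Every multicorrelation sequence has a decomposition \eqref{eq:dec}, with $\norm{\nil}_\infty\le\norm{\cor}_\infty$.
\end{theorem}

By \cite[Proposition~2.4]{Fr15}, every nilsequence is a uniform limit of multicorrelation sequences with linear iterates. Multicorrelation sequences are closed under sums and products, so $|\nul|^2$ is a uniform limit of multicorrelation sequences. Their iterates can be taken linear if those of $\cor$ are. In particular $\E_t|\nul(t)|^2$ exists, so Theorem~\ref{AH}, which is stated in \cite{AH} on $\N$, holds on $\Z$.

For a subgroup $K\le\Gamma$, let $\fI_K(X)$ be the factor of $K$-invariant functions. Let $X^{[K]}$ be the relative product of $X$ with itself over $\fI_K(X)$, with its measure $\mu^{[K]}$ and the diagonal action. An element $u\in\Gamma$ used in place of $K$ stands for the subgroup it generates. For a finite list $L$ of elements of $\Gamma$, define recursively
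\[
X^{[u,L]}=(X^{[u]})^{[L]},\qquad f^{[u,L]}=(f\otimes\bar f)^{[L]},
\]
the empty list having no effect. For nonempty $L$, the \emph{box seminorm} is given by $\norm f_L^{2^{|L|}}=\int f^{[L]}\,d\mu^{[L]}$. It does not depend on the order of $L$ \cite{Host}.

\begin{proposition}[Donoso, Ferr\'e Moragues, Koutsogiannis and Sun]\label{DFKS}
Let $p_1,\ldots,p_k\colon\Z^r\to\Gamma$ be nonconstant polynomials, and let $u_i\neq0$ be a coefficient of top degree of $p_i$. If $f_0,\ldots,f_k$ are bounded and $\E_n\int f_0\prod_iT^{p_i(n)}f_i\,d\mu\ne0$, then $\norm{f_0}_L>0$ for some list $L$ with entries among the $u_i$.
\end{proposition}

To obtain this from \cite[Theorem~2.5]{DFKS}, merge polynomials that differ by constants and compose with $T^{-p_1(n)}$. That theorem gives a box seminorm along subgroups containing the $u_i$, and box seminorms can only increase when the subgroups are made smaller.

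\subsection{Weights of polynomial families}

We use Bergelson's PET induction \cite{Ber}. Let $\mathcal F$ be a finite family of polynomials in $n\in\Z^r$, with a base point $p_*\in\mathcal F$. Its \emph{weight} is $(\ldots,w_2,w_1)$, where $w_e$ is the number of distinct top homogeneous parts of degree $e$ among the polynomials $p-p_*$, $p\in\mathcal F$. Weights are well ordered lexicographically. We need the following observation.
\begin{itemize}
\item[(W)] Let $\mathcal F'$ be a finite nonempty family. Suppose that for each $p'\in\mathcal F'$, the polynomial $p'-p_*$ has the same top homogeneous part as some nonconstant $p-p_*$ with $p\in\mathcal F$. Then $\mathcal F'$, with a suitable base point, has smaller weight than $\mathcal F$.
\end{itemize}
Indeed, choose $p'_*\in\mathcal F'$ so that $e=\deg(p'_*-p_*)$ is minimal. Then $w_e$ decreases and no $w_{e'}$ with $e'>e$ increases.

\begin{lemma}\label{PET}
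Let $k\ge1$ and $p_1,\ldots,p_k\in\Gamma[n]$, where $n\in\Z^r$. There are $s\geq1$ and polynomials $\pi_\omega(n,h)$, where $\omega\in\{0,1\}^s$ and $h\in(\Z^r)^s$, such that
\[
\Big|\E_n\int b_n\prod_iT^{p_i(n)}f_i\,d\mu\Big|^{2^s}\le\E_{n,h}\int\prod_\omega T^{\pi_\omega(n,h)}J^{|\omega|}b_{n+\omega\cdot h}\,d\mu
\]
whenever $|f_i|\le1$ and $b_n$ is a finite sum of products. Here $J$ is complex conjugation. Moreover:
\begin{itemize}
\item[(a)] $\pi_0=0$, each $\pi_\omega$ vanishes at $h=0$, and each $\pi_\omega$ is a signed sum of terms $p_i(n+\omega'\cdot h)$ with $\omega'\in\{0,1\}^s$;
\item[(b)] if $\omega_l=1$ and all $h_j$ with $j\ne l$ are set to $0$, then $\pi_\omega$ becomes $p_i(n)-p_i(n+h_l)$ for some $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose we have reached an expression $\E_{h,n}\int B_{n,h}\prod_iT^{p_i(n,h)}f_i\,d\mu$. Regard the $p_i$ as polynomials in $n$ with coefficients in $\Gamma[h]$, with base point $p_*$. Compose with $T^{-p_*(n,h)}$ and use Cauchy--Schwarz to remove the functions that no longer depend on $n$. Expand the square, writing the two variables as $n$ and $n+h'$, and compose with $T^{p_*(n,h)}$. The result is an expression of the same form, with
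\[
B_{n,h,h'}=B_{n,h}\cdot T^{p_*(n,h)-p_*(n+h',h)}\overline{B_{n+h',h}}.
\]
Its polynomials are $p_i(n,h)$ and $p_i(n+h',h)+p_*(n,h)-p_*(n+h',h)$, for those $i$ such that $p_i-p_*$ depends on $n$. By (W), no polynomials remain after finitely many steps. At each stage, every polynomial is a signed sum as in (a), and reduces to one of the original $p_i(n)$ at $h=0$. Hence (a) and (b) follow from the recursion for $B$.
\end{proof}

\subsection{Sparse sequences}

From now on, $a$ is either a nonconstant $q\in\Z[t]$ or the sequence $\floor{n^c}$ with $c>0$ noninteger. For bounded $F\colon\Z\to\mathbb C$ put, when the limits exist,
\[
\mathcal M(F)=\lim_{j\to\infty}\frac1{j!}\sum_{b=1}^{j!}\E_tF(q(b)+j!\,t)\quad\text{if }a=q,\qquad
\mathcal M(F)=\E_tF(t)\quad\text{if }a(n)=\floor{n^c}.
\]
Call $F$ \emph{good} if, for every generalized nilsequence $\psi$, the value $\mathcal M(\psi F)$ exists and
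\[
\lim_{N\to\infty}\frac1N\sum_{n=1}^N(\psi F)(a(n))=\mathcal M(\psi F).
\]

\begin{lemma}\label{good}
Good sequences form a vector space containing the constants. It is closed under multiplication by generalized nilsequences, under uniform limits, and under integration of uniformly bounded measurable families. A null-sequence that is null along $a$ is good. A good nonnegative null-sequence is null along $a$.
\end{lemma}

\begin{proof}
Only the claim about constants needs more than the definition and dominated convergence. Let $\psi(t)=F(g^tx)$ be a nilsequence. By \cite{Fr09}, the sequence $g^{\floor{n^c}}x$ is equidistributed in the closure of $(g^tx)_t$, which settles the case of fractional powers. Next, let $W_0$ be the number of components of this closure, so that each of its points $x'$ has connected orbit closure under $g^{W_0}$ \cite{Lei05}. For nonconstant $p\in\Z[t]$, the sequence $g^{W_0p(n)}x'$ is well distributed in that connected set, by \cite[Section~2]{Fr08} and \cite{Lei05}. Therefore
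\begin{equation}\label{eq:W}
\E_n\psi(q(Wn+b))=\E_t\psi(q(b)+Wt)\qquad\text{whenever }W_0\mid W.
\end{equation}
Averaging over $b$ settles the polynomial case.
\end{proof}

Fix a nonprincipal ultrafilter $\mathcal U$ on $\N$, and define the mean
\[
\m(F)=\lim_{N\to\mathcal U}\frac1N\sum_{n=1}^NF(a(n)).
\]
The next lemma says that $a$ is locally a polynomial with a fixed leading coefficient. Taylor expansions of this kind are used, for example, in \cite{Fr10}. Given $D\ge1$ and $\kappa\in\Z\setminus\{0\}$, put
\[
Q_y(n)=\kappa n^D+y_{D-1}n^{D-1}+\dots+y_0,\qquad y\in\Z^D,
\]
and define $\tau\colon\Z^D\to\Z^D$ by $Q_{\tau y}(n)=Q_y(n+1)$.

\begin{lemma}\label{local}
For suitable $D$ and $\kappa$, there is a $\tau$-invariant mean on $\ell^\infty(\Z^D)$ that agrees with $\m$ on functions of $y_0$. We denote it by $\m$ as well.
\end{lemma}

\begin{proof}
If $a=q$, define $y(n)$ by $Q_{y(n)}=q(n+\cdot)$ and average over $n$.

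Let $a(n)=\floor{\phi(n)}$ with $\phi(x)=x^c$. Take $D=\lceil c\rceil$ and $\kappa=1$, and put $\beta_i(n,k)=k^i\phi^{(i)}(n)/i!$. Fix $\varepsilon\gg\eta_0\gg\eta_1\gg\dots\gg\eta_D>0$, each sufficiently small in terms of the preceding one. For $M\to\infty$, consider the integer intervals
\[
I=[M,(1+\eta_D)M],\qquad I'=\{k\geq1:|\beta_D(M,k)-1|\le\eta_D\}.
\]
The length and the elements of $I'$ have order $M^{1-c/D}=o(M)$, and $\beta_D=1+O(\eta_D)$ on $I\times I'$.

Let $\xi\in\Z^{D-1}$ have first nonzero coordinate $\xi_i$, and let $k,k'\in I'$ differ by at least a fixed fraction of $|I'|$. For each $r\geq1$, the $r$-th derivative of
\[
n\mapsto\sum_{l=1}^{D-1}\xi_l\big(\beta_l(n,k)-\beta_l(n,k')\big)
\]
has order $M^{c(1-i/D)-r}$ on $I$. As $c(1-i/D)>0$, van der Corput's derivative tests \cite[Chapter~2]{GK} show that the corresponding exponential sum over $I$ is $o(M)$. By a second moment computation, the points $(\beta_i(n,k))_{1\le i<D}$, $k\in I'$, are therefore asymptotically equidistributed modulo $1$ for all but $o(M)$ values of $n\in I$.

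Let $E$ be the set of $(n,k)\in I\times I'$ such that $\beta_i(n,k)$ is within $\eta_i$ of an integer $y_i$ for $1\le i<D$. Put $y_0=a(n)$. For a uniformly random point of $E$, the law of $n$ is $o(1)$-close to uniform on $I$. By Taylor's formula,
\[
\beta_i(n+k,k)=\sum_{l=i}^D\binom li\beta_l(n,k)+o(1).
\]
So on $E$, the map $(n,k)\mapsto(n+k,k)$ changes $\beta_i$ by $O(\eta_{i+1})$ modulo $1$, for $0\le i<D$. We now use the equidistribution above and that of $n^c$. Outside an $O(\varepsilon)$ fraction of $E$, the image of $(n,k)$ lies in $E$, and $\beta_0(n,k)$ is at least $\eta_0$ away from the integers. For such pairs, $y(n+k,k)=\tau y(n,k)$.

Thus the law of $y$ is $\tau$-invariant up to $O(\varepsilon)$ in total variation. Mix these laws over intervals $I$ that cover all but $O(\varepsilon N)$ points of $[1,N]$. Let $N\to\mathcal U$, and then take a weak-star limit point as $\varepsilon\to0$.
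\end{proof}

\subsection{Hereditary factors}

A \emph{hereditary factor} $\fC$ assigns a factor $\fC(X)$ to each system $X$, in such a way that
\[
\fC(X)\subseteq\fC(Y)\qquad\text{and}\qquad\E(\fC(Y)\mid X)\subseteq\fC(X)
\]
whenever $Y$ is an extension of $X$. If $X'$ is any factor of $X$, then $\E(\cdot\mid X')$ preserves $\fC(X)$. So it commutes with the projection onto $\fC(X)$, and $\fC(X')=\fC(X)\cap X'$. We use this commutation freely. The trivial factor and $\fI_K$ are hereditary, and so are intersections and directed joins of hereditary factors. We write $\fC\ominus\fE$ for $\fC\cap\fE^\perp$. Bounded functions are dense in this space.

Let $Y$ be an extension of $X$. A factor $R$ of $Y$ is \emph{$K$-free} if $\E(R\mid X)\subseteq\fI_K(X)$. Define $\fC_{[K]}(X)$ as the closed span of all functions $\E(\theta r\mid X)$, where $Y$ is any extension, $\theta\in\fC(Y)$ is bounded, and $r$ is a bounded function in a $K$-free factor of $Y$.

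The main example is $Y=X^{[K]}$, whose second coordinate is $K$-free. Let $(\mu_x)$ be the disintegration of $\mu$ over $\fI_K$. For bounded $\theta$ on $X^{[K]}$ and bounded $f$ on $X$, put
\[
(\theta*f)(x)=\int\theta(x,x')f(x')\,d\mu_x(x'),\qquad
\widetilde\theta(x,x')=\int\theta(x,x'')\overline{\theta(x',x'')}\,d\mu_x(x'').
\]
For bounded $\phi$, Cauchy--Schwarz gives
\begin{equation}\label{eq:CS}
\Big|\int(\theta*f)\,\phi\,d\mu\Big|^2\le\norm f_2^2\,\big\lVert\E(\theta\cdot(\phi\otimes1)\mid1\otimes X)\big\rVert_2^2=\norm f_2^2\int\widetilde\theta\cdot(\phi\otimes\bar\phi)\,d\mu^{[K]}.
\end{equation}

\begin{lemma}\label{hered}
Let $\fC$ and $\fE$ be hereditary, and let $K,K'\le\Gamma$.
\begin{itemize}
\item[(a)] A function $v\in L^2(X)$ is orthogonal to $\fC_{[K]}(X)$ if and only if $\int(v\otimes\bar v)\theta\,d\mu^{[K]}=0$ for all bounded $\theta\in\fC(X^{[K]})$. The functions $\theta*f$ with such $\theta$ span a dense subspace of $\fC_{[K]}(X)$.
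\item[(b)] $\fC_{[K]}$ is a hereditary factor containing $\fC$ and $\fI_K$.
\item[(c)] $\fE\cap\fC_{[K]}\subseteq(\fE\cap\fC)_{[K]}$.
\item[(d)] $\fC_{[K]}\cap\fC_{[K']}\subseteq\fC_{[K+K']}$.
\item[(e)] If $\fI_\Gamma\subseteq\fC$ and $K$ has finite index, then $\fC_{[K]}\subseteq\fC_{[\Gamma]}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The functions $\theta*f$ lie in $\fC_{[K]}(X)$. If $v$ is orthogonal to all of them, then the stated integrals vanish. It remains to show that they do not all vanish when $\int v\theta r\ne0$, for some $Y,R,\theta,r$ as in the definition. We may enlarge $R$ to contain $\fI_K(X)$. Then $\E(f\mid R)=\E(f\mid\fI_K)$ for $f\in L^2(X)$, so $Y\times_RY$ is an extension of $X^{[K]}$. On this extension,
\[
\int(v\otimes\bar v)(\theta\otimes\bar\theta)=\norm{\E(v\theta\mid R)}_2^2>0.
\]
Since $\theta\otimes\bar\theta\in\fC(Y\times_RY)$, its conditional expectation on $X^{[K]}$ lies in $\fC(X^{[K]})$.

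(b) The product of two generators is a generator, as one sees on $Y_1\times_XY_2$, where $R_1\vee R_2$ is $K$-free. So $\fC_{[K]}(X)$ is a factor, and it clearly contains $\fC(X)$ and $\fI_K(X)$. If $Y$ extends $X$, then $Y^{[K]}$ extends $X^{[K]}$, and $\theta*f$ is the same whether computed in $X$ or in $Y$. Heredity now follows from (a).

(c) Let $X'=\fE(X)$. Every function on $X'^{[K]}$ lies in $\fE(X'^{[K]})$. Hence (a) gives $\fC_{[K]}(X')=(\fE\cap\fC)_{[K]}(X')$.

(d) Passing to a factor, assume that $X=\fC_{[K]}(X)=\fC_{[K']}(X)$. By (a), $L^2(X)$ is spanned by the functions
\[
\theta*(\theta'*f)=\E\big(\theta(x,x')\theta'(x',x'')f(x'')\mid x\big),\qquad\theta\in\fC(X^{[K]}),\ \theta'\in\fC(X^{[K']}).
\]
Here $X^{[K]}$ and $X^{[K']}$ are joined relatively independently over $x'$. The coordinate $x''$ is $(K+K')$-free, because $\E(\E(\cdot\mid\fI_{K'})\mid\fI_K)=\E(\cdot\mid\fI_{K+K'})$.

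(e) Let $Y=X^{[K]}\times A$, where $A$ is a set of representatives of $\Gamma/K$, with the uniform measure and the trivial action. The coordinate $x''=T^\gamma x'$ of the point $(x,x',\gamma)$ is $\Gamma$-free. The indicators $1_\gamma$ lie in $\fC(Y)$, and $\theta*f=\sum_{\gamma\in A}\E\big(\theta1_\gamma\cdot(T^{-\gamma}f)(x'')\mid x\big)$.
\end{proof}

For lists, put $\fC_{[u,L]}=(\fC_{[L]})_{[u]}$. By (a), a bounded function $v$ satisfies
\begin{equation}\label{eq:list}
v\perp\fC_{[L]}(X)\quad\Longleftrightarrow\quad v^{[L]}\perp\fC(X^{[L]}).
\end{equation}
The factor $\fC_{[L]}$ grows when entries are inserted in $L$. For $H\le\Gamma$, let $\fC_{\out(H)}$ be the directed join of the $\fC_{[L]}$ over all lists in $\Gamma\setminus H$. When $\fC$ is trivial, we write $\fZ_L$ and $\fZ_{\out(H)}$. By \eqref{eq:list}, $v\perp\fZ_L$ means that $\norm v_L=0$. So $\fZ_L$ does not depend on the order of $L$. Since $\fZ_u=\fI_u$, this gives
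\begin{equation}\label{eq:swap}
(\fZ_{\out(H)})_{[u]}=(\fI_u)_{\out(H)}\quad\text{for all }u,\qquad(\fZ_{\out(H)})_{[u]}=\fZ_{\out(H)}\quad\text{for }u\notin H.
\end{equation}

\begin{lemma}\label{kernel}
Let $X'\supseteq\fI_K(X)$ be a factor of $X$. Let $V\subseteq L^2(X^{[K]})$ be the closed span of the functions $g\otimes g'$ with $g,g'$ bounded and $g\perp X'$. Then $\fC_{[K]}(X)\ominus X'$ is spanned by functions $\theta*f$ with $\theta\in\fC(X^{[K]})\cap V$. For such $\theta$ we also have $\widetilde\theta\in\fC(X^{[K]})\cap V$.
\end{lemma}

\begin{proof}
We have $\E(g\otimes g'\mid X'\otimes X)=\E(g\mid X')\otimes g'$. So $V$ is the orthocomplement of the factor $X'\otimes X$, and projecting $\theta*f$ onto $X'^\perp$ amounts to projecting $\theta$ onto $V$. The latter projection preserves boundedness and preserves $\fC(X^{[K]})$. This proves the first claim.

The function $\widetilde\theta$ is a conditional expectation of $\theta(x,x'')\overline{\theta(x',x'')}$, taken from the threefold relative product over $\fI_K$. So it lies in $\fC(X^{[K]})$. Approximating the first copy of $\theta$ by sums of functions $g\otimes g'$ with $g\perp X'$ shows that $\widetilde\theta\in V$.
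\end{proof}

We now state the descent argument, which will be applied twice. Suppose we are given a collection of pairs $(Y,\Neg)$, where $Y$ is a system and $\Neg$ is a closed subspace of $L^2(Y)$. Assume the following.
\begin{itemize}
\item[(S)] For each pair $(Y,\Neg)$ and each $u\in\Gamma$, there is a pair $(Y^{[u]},\Neg')$ such that, for bounded $\theta$ and $f$, if $\widetilde\theta\in\Neg'$ then $\theta*f\in\Neg$.
\end{itemize}
Fix a hereditary factor $\fB$, called the \emph{base}. A hereditary factor $\fC$ is \emph{safe} if $\fC(Y)\ominus\fB(Y)\subseteq\Neg$ for every pair. Hereditary factors contained in $\fB$, or in a safe factor, are safe. So are directed joins of safe factors.

\begin{lemma}[Descent]\label{descent}
Let $\fC,\fE$ be hereditary and let $H\le\Gamma$. Suppose that $\fE\cap\fC$ is safe, and that $\fE\cap\fB_{[u]}$ is safe for every $u\notin H$. Then $\fE\cap\fC_{\out(H)}$ is safe. If in addition $\fE(Y)\ominus\fC_{\out(H)}(Y)\subseteq\Neg$ for every pair, then $\fE$ is safe.
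\end{lemma}

\begin{proof}
The last assertion follows from the first by projecting onto $\fC_{\out(H)}$. For the first, by iteration it suffices to show that $\fE\cap\fC_{[u]}$ is safe when $u\notin H$.

Let $v\in(\fE\cap\fC_{[u]})\ominus\fB$. Its projection onto $\fB_{[u]}$ lies in $(\fE\cap\fB_{[u]})\ominus\fB$, hence in $\Neg$. By Lemma~\ref{hered}(c), the remainder lies in $(\fE\cap\fC)_{[u]}\ominus\fB_{[u]}$. Apply Lemma~\ref{kernel} with $X'=\fB_{[u]}(Y)$. It shows that the remainder is approximated by sums of functions $\theta*f$ with $\widetilde\theta\in(\fE\cap\fC)(Y^{[u]})\cap V$. By the definition of $\fB_{[u]}$, the space $V$ is orthogonal to $\fB(Y^{[u]})$. Since $\fE\cap\fC$ is safe, we get $\widetilde\theta\in\Neg'$, and (S) gives $\theta*f\in\Neg$.
\end{proof}

\section{The proof of the main result}

Theorem~\ref{main} will follow from the next statement.

\begin{proposition}\label{allgood}
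Every multicorrelation sequence of a $\Z^d$-system is good.
\end{proposition}

We argue by induction on $d$, the case $d=0$ being trivial. So assume that the proposition holds for all smaller $d$. For $K\le\Gamma$, let $\bar K$ be the group of elements of $\Gamma$ having a nonzero multiple in $K$.

\subsection{Separating the iterates}

Fix a subgroup $H=\bar H\ne\Gamma$. Call $g\in\Gamma[t]$ \emph{inner} if it is constant modulo $H$, and \emph{outer} otherwise. Let $\sA_\inn(X)$ and $\sA_\out(X)$ be the algebras spanned by the products with inner iterates and with outer iterates, respectively. Since $H$ has rank less than $d$, the induction hypothesis gives
\begin{equation}\label{eq:inner}
t\mapsto\int\Phi_t\,d\mu\ \text{ is good, for every system $X$ and every }\Phi\in\sA_\inn(X).
\end{equation}

\begin{proposition}\label{separate}
Let $\Phi\in\sA_\inn(X)$ and $\Psi\in\sA_\out(X)$. If $\m(\int\Phi_t\Psi_t\,d\mu)\ne0$, then
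\[
\m\big(\norm{\Phi_t}_L^{2^{|L|}}\big)>0
\]
for some nonempty list $L$ in $\Gamma\setminus H$.
\end{proposition}

We first make the time variable part of the system. Let $Q(n)=Q_y(n)$ and $\tau$ be as in Lemma~\ref{local}, and let $P=\Gamma[y_0,\ldots,y_{D-1}]$. The maps $y\mapsto T^{p(y)}f$, with $p\in P$ and $f\in L^\infty(\mu)$, generate a commutative $*$-algebra. It carries the state $b\mapsto\m(\int b_y\,d\mu)$, whose Hilbert space is separable. We may thus regard the algebra as an $L^2$-dense algebra of bounded functions on a standard probability space $\Omega(X)$. The formulas
\[
(T^pb)_y=T^{p(y)}b_y,\qquad(\tau b)_y=b_{\tau y}
\]
define a measure-preserving action of $P\supseteq\Gamma$ and a measure-preserving transformation $\tau$. A sequence $(\Phi_t)$ is identified with the map $y\mapsto\Phi_{y_0}$. Note that $\tau^n(T^{g(y_0)}f)=T^{g(Q(n))}f$. Let $Y(X)$ be the factor of the $\Gamma$-system $\Omega(X)$ generated by $\sA_\inn(X)$, and put
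\[
\Neg(X)=\{w\in L^2(Y(X)):w\perp\sA_\out(X)\}.
\]

\begin{lemma}\label{slices}
For $K\le\Gamma$ and $\Phi\in\sA_\inn(X)$, the projection of $\Phi$ onto $\fI_K(Y(X))$ is represented by the sequence $t\mapsto\E(\Phi_t\mid\fI_K)$. Consequently:
\begin{itemize}
\item[(a)] $K$-invariant functions on $Y(X)$ are invariant under the group $K[y]\le P$;
\item[(b)] $Y(X^{[K]})=Y(X)^{[K]}$, and $\norm\Phi_L^{2^{|L|}}=\m\big(\norm{\Phi_t}_L^{2^{|L|}}\big)$;
\item[(c)] the pairs $(Y(X),\Neg(X))$ satisfy \textup{(S)}.
\end{itemize}
\end{lemma}

\begin{proof}
Put $F_\gamma(t)=\int T^\gamma\Phi_t\cdot\overline{\Phi_t}\,d\mu$. Then $\E_{\gamma\in K}F_\gamma(t)=\int\Phi_t\otimes\overline{\Phi_t}\,d\mu^{[K]}$. If $a(n)=\floor{n^c}$, then $\m$ agrees with $\E_t$ on all these sequences, by \eqref{eq:inner}. If $a=q$, then $\m$ is itself a polynomial average. In both cases the Fubini principle gives
\[
\E_{\gamma\in K}\m(F_\gamma)=\m(\E_{\gamma\in K}F_\gamma).
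\]
Let $A_N$ denote averaging over a F\o lner sequence of $K$. It follows that
\[
\m\big(\norm{A_N\Phi_t-\E(\Phi_t\mid\fI_K)}_2^2\big)=\m\big(\norm{A_N\Phi_t}_2^2\big)-\m\big(\norm{\E(\Phi_t\mid\fI_K)}_2^2\big)\longrightarrow0.
\]
This proves the first claim, and (a) follows.

The system $Y(X^{[K]})$ is generated by the sequences $\Phi\otimes\Phi'$ with $\Phi,\Phi'\in\sA_\inn(X)$. By the first claim, these have the same integrals on $Y(X^{[K]})$ as on $Y(X)^{[K]}$. This gives (b), the second part by iteration.

For (c), first let $f\in\sA_\inn(X)$ and let $\theta$ be a finite sum of sequences $\Phi\otimes\Phi'$. By the first claim, $\theta*f$ and $\widetilde\theta$ may be computed separately for each $t$. Applying \eqref{eq:CS} for each $t$, and then Cauchy--Schwarz for $\m$, we obtain
\[
\Big|\int_{\Omega(X)}(\theta*f)\,\Psi\Big|^2\le\norm f_2^2\int_{\Omega(X^{[u]})}\widetilde\theta\cdot(\Psi\otimes\overline\Psi),\qquad\Psi\in\sA_\out(X).
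\]
This extends to all bounded $\theta$ and $f$ by $L^2$ approximation. As $\Psi\otimes\overline\Psi\in\sA_\out(X^{[u]})$, property (S) follows.
\end{proof}

\begin{lemma}\label{oneround}
For every $K\le H$ we have $\fI_K(Y(X))\ominus\fZ_{\out(\bar K)}(Y(X))\subseteq\Neg(X)$.
\end{lemma}

\begin{proof}
Let $w$ be a bounded function in the space on the left. Let $\mathcal O$ be the $\sigma$-algebra on $\Omega=\Omega(X)$ generated by the functions
\begin{equation}\label{eq:O}
T^{g(y_0)+p(y)}f,\qquad g\text{ outer},\quad p\in K[y],\quad f\in L^\infty(\mu).
\end{equation}
It is invariant under $\Gamma+K[y]$. By Lemma~\ref{slices}(a) and heredity, $b=\E(w\mid\mathcal O)$ is $K[y]$-invariant and orthogonal to $\fZ_{\out(\bar K)}(\Omega)$. It suffices to prove that $b=0$, so suppose otherwise. Below, we apply Lemma~\ref{PET} and Proposition~\ref{DFKS} to finitely generated subgroups of $P$ acting on $\Omega$.

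We first remove the inner iterates. As $\int b\bar w\ne0$, there is a product $\Phi=\prod_iT^{g_i(y_0)}f_i$ with inner iterates and $|f_i|\le1$ such that $\int b\Phi\ne0$. Approximate $b$ in $L^2$ by uniformly bounded elements $b'$ of the algebra generated by the functions \eqref{eq:O}. By $\tau$-invariance,
\[
\int b'\Phi=\E_n\int\tau^nb'\cdot\prod_iT^{g_i(Q(n))}f_i .
\]
Apply Lemma~\ref{PET} with $b_n=\tau^nb'$. By part (a) of that lemma and $\tau$-invariance, the resulting integral does not depend on $n$, so we set $n=0$. The lower bound is uniform as $b'\to b$. We may therefore replace the copy of $b'$ indexed by $\omega=0$ with $b$. Expanding the other copies, we find bounded functions $f_j'$ such that
\begin{equation}\label{eq:first}
\E_{h\in\Z^s}\int b\cdot\prod_jT^{p_j(h)}f_j'\ne0,
\end{equation}
where each $p_j\in P[h]$ has the form
\[
\pi_\omega(0,h)+g(Q(\omega\cdot h))+p(\tau^{\omega\cdot h}y),\qquad\omega\ne0,\quad g\text{ outer},\quad p\in K[y].
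\]
The first and last terms have coefficients in $H[y]$, so $p_j$ is nonconstant modulo $H[y]$. Call a polynomial in variables $z=(z_i)$ \emph{special} if it has the form
\[
\sum_AG_A\Big(Q\Big(\sum_{i\in A}z_i\Big)\Big),\qquad G_A\in\Gamma[t],
\]
where $A$ runs over sets of indices. Each $p_j$ is special modulo $K[y]$.

Next we remove the functions $f_j'$. Apply Lemma~\ref{PET} to \eqref{eq:first}, with the constant sequence $b$. Writing $z$ for the list of all scalar variables, we obtain
\begin{equation}\label{eq:second}
\E_z\int b\cdot\prod_{\omega\ne0}T^{\pi'_\omega(z)}J^{|\omega|}b\ne0.
\end{equation}
By parts (a) and (b) of that lemma, each $\pi'_\omega$ is special modulo $K[y]$ and nonconstant modulo $H[y]$. Write $\Gamma=\bar K\oplus\Gamma'$, and let $\rho_\omega$ be the $\Gamma'[y]$-component of $\pi'_\omega$. It is nonconstant and special, with all $G_A\in\Gamma'[t]$.

We claim that the top-degree coefficients of $\rho_\omega$ lie in $\Gamma'$, that is, they do not involve $y$. The coefficient of $z^\alpha$ is a multinomial coefficient times the coefficient of $n^{|\alpha|}$ in $G(Q(n))$, where $G=\sum_{A\supseteq\operatorname{supp}\alpha}G_A$. The polynomial $G$ depends only on the support of $\alpha$. So if $z^\alpha$ occurs in $\rho_\omega$ and has top degree, then $|\alpha|=\deg G(Q(n))$: otherwise a monomial of higher degree with the same support would occur. The leading coefficient of $G(Q(n))$ is $\kappa^{\deg G}$ times that of $G$, which proves the claim.

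Choose $W\geq1$ with $W\bar K\subseteq K$. The average \eqref{eq:second} remains nonzero after a substitution $z\mapsto z_0+Wz$, for some $z_0$. After this substitution, $\pi'_\omega-\rho_\omega$ is constant modulo $K[y]$. Since $b$ is $K[y]$-invariant, there are bounded functions $b_\omega$ with
\[
\E_z\int b\cdot\prod_{\omega\ne0}T^{\rho_\omega(z_0+Wz)}b_\omega\ne0.
\]
Proposition~\ref{DFKS} and the claim give $\norm b_L>0$ for a list $L$ in $\Gamma'\setminus\{0\}\subseteq\Gamma\setminus\bar K$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{separate}]
Use the pairs $(Y(X),\Neg(X))$, with base $\fZ=\fZ_{\out(H)}$. We show that $\fI_K$ is safe for every $K\le H$, by downward induction on the rank of $K$.

First we check that $\fI_K\cap\fZ_{[u]}$ is safe for $u\notin\bar K$. If $u\notin H$, then $\fZ_{[u]}=\fZ$ by \eqref{eq:swap}, and there is nothing to prove. If $u\in H$, then $\fI_K\cap\fI_u=\fI_{K+\Z u}$ is safe by induction. Apply Lemma~\ref{descent} with $\fE=\fI_K$, $\fC=\fI_u$ and the subgroup $H$; its second hypothesis is the case just treated. It shows that $\fI_K\cap(\fI_u)_{\out(H)}$ is safe, and this factor equals $\fI_K\cap\fZ_{[u]}$ by \eqref{eq:swap}.

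Now apply Lemma~\ref{descent} with $\fE=\fI_K$, with $\fC$ trivial, and with the subgroup $\bar K$. Together with Lemma~\ref{oneround}, it shows that $\fI_K$ is safe.

For $K=0$, this says that every function on $Y(X)$ orthogonal to $\fZ$ lies in $\Neg(X)$. The given $\Phi$ does not lie in $\Neg(X)$. So $\norm\Phi_L>0$ for some list $L$ in $\Gamma\setminus H$, and Lemma~\ref{slices}(b) finishes the proof.
\end{proof}

\subsection{Basic functions and the induction on the weight}

We now prove Proposition~\ref{allgood} for the given $d$, by a second induction on the weight of the family of iterates. Composing with a suitable $T^{-g(t)}$, we may assume that the base point is $0$. In weight zero the sequence is constant, hence good. Otherwise, let $S\subseteq\Gamma[t]$ be the set of all polynomials having the same leading term as one of the nonconstant iterates. Let $\sA(X)$ be the algebra spanned by the products with iterates in $S$. It is invariant under shifts of $t$. By (W) and the induction hypothesis,
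\begin{equation}\label{eq:lower}
t\mapsto\int\Phi_t\,d\mu\ \text{ is good, for every system $X$ and every }\Phi\in\sA(X).
\end{equation}
Our task is to show that $\int f_0\Phi_t\,d\mu$ is good for all bounded $f_0$ and all $\Phi\in\sA(X)$.

We use a hereditary version of the basic functions of \cite{AH}. A \emph{basic function} on a system $Y$ is a function
\[
F=\E_t\,\psi_t\Phi_t,\qquad\Phi\in\sA(Y),\qquad\psi_t=\prod_{l=1}^r\E(\Psi^l_t\mid\fI_\Gamma),
\]
where $\Psi^1,\ldots,\Psi^r$ are products with arbitrary iterates. The limit exists in $L^2$, because $\psi_t\Phi_t$ is a conditional expectation of a sum of products on a relative power of $Y$ over $\fI_\Gamma$. Let $\fB(X)$ be the closed span of the functions $\E(F\mid X)$, where $F$ is basic on some extension of $X$.

\begin{lemma}\label{basic}
The assignment $\fB$ is a hereditary factor containing $\fI_\Gamma$. Let $\Phi\in\sA(X)$.
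\begin{itemize}
\item[(a)] If $v\perp\fB(X)$, then $\norm{\E(v\Phi_t\mid\fI_\Gamma)}_2$ is a null-sequence.
\item[(b)] If $v\in\fB(X)$, then $\int v\Phi_t\,d\mu$ is good.
\end{itemize}
\end{lemma}

\begin{proof}
Any two extensions of $X$ can be joined relatively independently over $X$, and basic functions remain basic on extensions. This gives heredity. It also reduces closure under multiplication to the case of two basic functions on one system. By the Fubini principle, their product
\[
FF'=\E_h\E_t\,(\psi_t\psi'_{t+h})(\Phi_t\Phi'_{t+h})
\]
is a limit of averages of basic functions. So $\fB(X)$ is a factor. Taking $\Phi=1$ and $\psi_t$ independent of $t$ shows that it contains $\fI_\Gamma(X)$.

(a) We may assume that $v$ is bounded and that $\Phi$ is a product. With $\psi_t=\E(\overline{v\Phi_t}\mid\fI_\Gamma)$, we have $\E_t\norm{\psi_t}_2^2=\int v\cdot\E_t\psi_t\Phi_t\,d\mu=0$.

(b) Good sequences are closed under uniform limits. So, after passing to an extension, we may assume that $v=\E_t\psi_t\Phi'_t$ is basic. This identity persists on almost every ergodic component, since the averages converge there and a subsequence of them converges to $v$ almost everywhere. By Lemma~\ref{good} we may therefore assume that $X$ is ergodic. Then $\psi_t$ is a scalar multicorrelation sequence. By Theorem~\ref{AH}, $v=\E_t\nil(t)\Phi'_t$ for some generalized nilsequence $\nil$. The convergence is uniform over intervals, so $\int v\Phi_t\,d\mu$ is the uniform limit, as $M\to\infty$, of
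\[
\frac1M\sum_{h=1}^M\nil(t+h)\int\Phi'_{t+h}\Phi_t\,d\mu .
\]
These sequences are good by \eqref{eq:lower} and Lemma~\ref{good}.
\end{proof}

It remains to treat the functions orthogonal to $\fB$. For the rest of this subsection, put
\[
\Neg(X)=\Big\{v\in L^2(X):\m\Big(\Big|\int v\Phi_t\,d\mu\Big|^2\Big)=0\ \text{ for all }\Phi\in\sA(X)\Big\}.
\]
If $\Phi\in\sA(X)$, then $\Phi\otimes\overline\Phi\in\sA(X^{[K]})$. So by \eqref{eq:CS}, the pairs $(X,\Neg(X))$ satisfy (S). We take $\fB$ as the base.

\begin{lemma}\label{top}
If $K$ has finite index, then $\fB_{[K]}$ is safe.
\end{lemma}

\begin{proof}
By Lemma~\ref{hered}(e), we may take $K=\Gamma$. Apply Lemma~\ref{kernel} with $X'=\fB(X)$. It suffices to show that $\theta*f\in\Neg(X)$ for bounded $\theta\in\fB(X^{[\Gamma]})\cap V$. Given $\Phi\in\sA(X)$, consider
\[
F(t)=\big\lVert\E(\theta\cdot(\Phi_t\otimes1)\mid1\otimes X)\big\rVert_2^2=\int\widetilde\theta\cdot(\Phi_t\otimes\overline{\Phi_t})\,d\mu^{[\Gamma]}.
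\]
Since $\widetilde\theta\in\fB(X^{[\Gamma]})$, Lemma~\ref{basic}(b) shows that $F$ is good. If $\theta$ is replaced by $g\otimes g'$ with $g\perp\fB(X)$, the conditional expectation above becomes $g'\,\E(g\Phi_t\mid\fI_\Gamma)$, whose norm is null by Lemma~\ref{basic}(a). Since $\theta\in V$, it follows that $F$ is a null-sequence. As $F\geq0$, Lemma~\ref{good} gives $\m(F)=0$, and \eqref{eq:CS} completes the proof.
\end{proof}

\begin{lemma}\label{outside}
If $H=\bar H\ne\Gamma$ and $v\perp\fB_{\out(H)}(X)$, then $v\in\Neg(X)$.
\end{lemma}

\begin{proof}
We may assume that $v$ is bounded. Suppose that $\m(|\int v\Phi_t\,d\mu|^2)>0$ for a product $\Phi$ with iterates in $S$. Write $\Phi=\Phi'\Phi''$, collecting the inner iterates in $\Phi'$ and the outer ones in $\Phi''$. Choose $u\notin H$. Since $|\int w\,d\mu|^2\le\int w\otimes\bar w\,d\mu^{[u]}$, Proposition~\ref{separate} applies on $X^{[u]}$ to the products $(v\Phi')^{[u]}$ and $(\Phi'')^{[u]}$. It gives a list $L$ in $\Gamma\setminus H$ such that $\m(F)>0$, where
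\[
F(t)=\int v^{[u,L]}\cdot(\Phi'_t)^{[u,L]}\,d\mu^{[u,L]}\geq0.
\]
By \eqref{eq:inner}, $F$ is good, so it is not a null-sequence. Since $(\Phi')^{[u,L]}\in\sA(X^{[u,L]})$, Lemma~\ref{basic}(a) shows that $v^{[u,L]}$ is not orthogonal to $\fB(X^{[u,L]})$. By \eqref{eq:list}, this contradicts the hypothesis on $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{allgood}]
We show that $\fB_{[K]}$ is safe for every $K\le\Gamma$, by downward induction on the rank of $K$. Lemma~\ref{top} covers the case of full rank. Otherwise put $H=\bar K$. For $u\notin H$, Lemma~\ref{hered}(d) gives
\[
\fB_{[K]}\cap\fB_{[u]}\subseteq\fB_{[K+\Z u]},
\]
and the right side is safe by induction. Apply Lemma~\ref{descent} with $\fE=\fB_{[K]}$ and $\fC=\fB$. Together with Lemma~\ref{outside}, it shows that $\fB_{[K]}$ is safe.

For $K=0$, the factor $\fB_{[K]}(X)$ is all of $X$. Hence every $v\perp\fB(X)$ lies in $\Neg(X)$. The ultrafilter was arbitrary, so $\int v\Phi_t\,d\mu$ is null along $a$ for every $\Phi\in\sA(X)$. It is also a null-sequence by Lemma~\ref{basic}(a), so it is good. Splitting $f_0$ into $\E(f_0\mid\fB(X))$ and such a function $v$, and using Lemma~\ref{basic}(b), we conclude that $\int f_0\Phi_t\,d\mu$ is good. This closes both inductions.
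\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $\cor=\nil+\nul$ as in Theorem~\ref{AH}. By Proposition~\ref{allgood} and Lemma~\ref{good}, the nonnegative null-sequence
\[
|\nul|^2=|\cor|^2-\overline\nil\cor-\nil\overline\cor+|\nil|^2
\]
is good. So $\nul$ is null along $a$, whether $a=q$ or $a(n)=\floor{n^c}$.

We pass to the primes by the usual transference, as in \cite{FK}. Let $\Lambda$ be the von Mangoldt function. Put $W=\prod_{p\le w}p$ and $\Lambda_{w,b}(n)=\frac{\varphi(W)}W\Lambda(Wn+b)$. For a multicorrelation sequence $F$, we have
\begin{equation}\label{eq:primes}
\lim_{w\to\infty}\limsup_{N\to\infty}\max_{\substack{1\le b\le W\\(b,W)=1}}\Big|\frac1N\sum_{n=1}^N(\Lambda_{w,b}(n)-1)\,F(a(Wn+b))\Big|=0
\end{equation}
in two cases: when $a=q$, by \cite[Proposition~3.6]{FHK}, and when $a(n)=\floor{n^c}$ and the iterates of $F$ are linear, by \cite[Theorem~1.1]{KT}. The identity \eqref{eq:primes} passes to uniform limits. By the remark after Theorem~\ref{AH}, it therefore holds for $F=|\nul|^2$ in cases (i) and (iii). For this $F$, the sequence $F(a(Wn+b))$ has mean zero for all $W$ and $b$. Hence $\frac1N\sum_{n\le N}\Lambda(n)|\nul(a(n))|^2\to0$. By partial summation, $\nul$ is null along $a(\mathrm p_n)$.
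\end{proof}

Corollary~\ref{cor:limit} is the case $\psi=1$ of the goodness of $\cor$.

\begin{proof}[Proof of Corollary~\ref{cor:rec}]
By the uniform version \cite[Section~4]{FHK} of the Bergelson--Leibman theorem \cite{BL96}, there is $\delta>0$ such that $\E_t\cor(Wt)\geq\delta$ for all $W\geq1$. For noninteger $c$, the claim follows from Corollary~\ref{cor:limit}. It remains to treat an intersective polynomial $a=q$. Choose a real nilsequence $\psi$ with $\norm{\nil-\psi}_\infty\le\delta/4$. Then choose $W$ as in \eqref{eq:W}, and $b$ such that $W\mid q(b)$. Since $\nul$ is null along $q(Wn+b)$,
\[
\E_n\cor(q(Wn+b))\geq\E_n\psi(q(Wn+b))-\frac\delta4=\E_t\psi(Wt)-\frac\delta4\geq\E_t\cor(Wt)-\frac\delta2\geq\frac\delta2 .
\]
As $\cor\geq0$, we obtain $\E_n\cor(q(n))\geq\delta/(2W)$.
\end{proof}

\end{document}
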